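\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}

\begin{document}

\title{Malle's Conjecture for Galois $S_4\times H$ Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of Galois $S_4$ fields with discriminant at most $X$ is asymptotic to an explicit constant times $X^{1/12}\ln X$, as Malle's conjecture predicts. More generally, we prove the conjecture over $\Q$ for $S_4\times H$ in its regular representation, for every nilpotent group $H$ of odd order, with a secondary term and a power saving error. The key uniformity estimate says that there are $O_\epsilon(Y^{1+\epsilon})$ quartic $S_4$ fields whose ramified primes have product at most $Y$. We deduce it from the uniform Bombieri--Lang theorem of Alp\"oge et al., applied to quotients of Fermat hypersurfaces.
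\end{abstract}

\section{Introduction}
For a transitive group $G\subset S_n$, let $N(G,X)$ be the number of isomorphism classes of degree $n$ number fields with Galois group $G$ and absolute discriminant at most $X$. Malle \cite{Mal02,Mal04} conjectured that $N(G,X)\sim CX^{1/a(G)}\ln^{b(G)-1}X$, with invariants $a(G)$ and $b(G)$ that we recall in section 2.3. When $G$ acts regularly, this is the problem of counting Galois fields by their own discriminant. The regular action tends to be a hard case, because all kinds of ramification then contribute to the discriminant at comparable rates.

In the regular representation the conjecture is known for abelian groups \cite{M85,Wri89}, for $S_3$ by Bhargava and Wood \cite{BW08} and by Belabas and Fouvry \cite{BF}, for $D_4$ by Shankar and Varma \cite{SV}, and for $D_6$ by Koymans, Lemke Oliver, Sofos and Thorne \cite{KLST}. It is also known for many groups whose elements of minimal index generate an abelian subgroup \cite{KP,ALOWW}. For $S_4$, Bhargava \cite{Bha05} counted the quartic fields, and the two sextic actions were treated by Alberts, Lemke Oliver, Wang and Wood \cite{ALOWW} and by Yuan \cite{Yuan}. Wang \cite{Wang} counted the composita of $S_n$ fields, $n=3,4,5$, with abelian fields. That paper concerns $S_n\times A$ in degree $n|A|$, under conditions on $|A|$ which were removed in \cite{MTTW}, and it asks which subfields of the Galois closure give an ordering that obeys Malle's prediction.

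In this paper we treat the Galois closure itself, for $n=4$.

\begin{theorem}\label{main}
Let $H$ be a nilpotent group of odd order, and let $S_4\times H$ act regularly. There are constants $C>0$ and $C'$ such that, with $Y=X^{1/(12|H|)}$,
$$N(S_4\times H,X)=CY\ln Y+C'Y+O_H(Y^{1-\eta}).$$
Here $\eta>0$ is an absolute constant.
\end{theorem}

The constant $C$ is a convergent sum of Euler products, given in (\ref{constant}). When $H$ is trivial there is a single product.

\begin{corollary}\label{cor}
The number of Galois $S_4$ fields with absolute discriminant at most $X$ is asymptotic to
$$\frac{5}{288}\prod_p\Big(1-\frac1p\Big)^2m_p\cdot X^{1/12}\ln X,$$
where $m_p=1+2p^{-1}+p^{-4/3}+p^{-3/2}$ for $p\ge5$, and $m_2$, $m_3$ are the finite sums in (\ref{mass}) with $L=\Q$.
\end{corollary}

There are two difficulties. The first is that transpositions and double transpositions have the same index, so that both the cubic resolvent and the extension above it vary in the main term. This already happens for the sextic action in \cite{Yuan}, and we follow the strategy of that paper.

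The second difficulty comes from $3$-cycles. Suppose that a cubic field $F$ with fixed quadratic resolvent is totally ramified at $b$, so that $\Disc(F)\asymp b^2$. It lies in at least $|\mathrm{Cl}(F)[2]|-1$ Galois $S_4$ fields with $\Disc^{1/12}\asymp b^{4/3}$. To reach even the correct power of $X$, one must therefore bound this $2$-torsion by about $\Disc(F)^{1/6}$ on average over a thin family. The pointwise bound of \cite{BSTTTZ} has exponent $0.278\dots$. We use the following estimate, whose exponent is optimal.

\begin{theorem}\label{rad}
The number of quartic $S_4$ fields whose ramified primes have product at most $Y$ is $O_\epsilon(Y^{1+\epsilon})$.
\end{theorem}

The proof views $S_4$ as the rotation group of a cube. Each nontrivial rotation fixes exactly a line, so in this representation all tame inertia groups have the same conductor. We attach to each field many rational points on a quotient of affine space, an idea which goes back to Ellenberg and Venkatesh \cite{EV06} and Yasuda \cite{Yas}. We then bound the number of points by cutting the quotient into varieties of general type, as Ben-Porath \cite{BP} does in order to count polynomials with a given Galois group. By working with many fields at once, we need only a single cut, by a Fermat form.

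This last step uses the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{Alp}, in the form stated in Theorem \ref{UBL} below. Its proof is recent and, according to \cite[Remark 2.17]{BP}, is so far available only in Lean. We use it as a black box, and Theorems \ref{main} and \ref{rad} both depend on it. Our argument does not cover other base fields, groups $H$ of even order, or Galois $S_5$ fields.

Section 2 describes the discriminant and computes Malle's invariants. Section 3 proves a product lemma for two parameters that are not independent. Section 4 contains Theorem \ref{rad} and two further uniformity estimates, one for each parameter. Section 5 combines them to prove Theorem \ref{main}.\\

\noindent\textbf{Notations}\\
$\Disc(K)$: the absolute value of the discriminant of $K$\\
$\ram(K)$: the product of the primes that ramify in $K$\\
$\tilde K$: the Galois closure of $K$ in $\bar\Q\subset\mathbb{C}$\\
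$K_p$: a quartic \'etale $\Q_p$-algebra, with discriminant ideal generated by the $p$-power $\Disc(K_p)$\\
$\omega(n)$: the number of primes dividing $n$\\
$\epsilon$: an arbitrarily small positive number; implied constants may depend on $\epsilon$ and $H$\\
$\delta,\kappa$: absolute constants with $0<\delta\le1/4$ and $\kappa\ge1$, which may change between statements\\
Fields and algebras are always counted up to isomorphism.

\section{Discriminant of the Galois Compositum}
\subsection{General Description}
For a Galois number field $M$ put $\hgt(M)=\Disc(M)^{2/[M:\Q]}$. It is a product of local factors $\hgt_p(M)\ge1$, each depending only on the completion of $M$ at $p$. If $p$ is tame with inertia group of order $e$, then
\begin{equation}\label{tame}
\hgt_p(M)=p^{2(1-1/e)}.
\end{equation}
This equals $p$ when $e=2$, and lies between $p^{4/3}$ and $p^2$ when $e\ge3$. At wild primes, $\hgt_p(M)$ is bounded in terms of $[M:\Q]$.

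Table 1 gives the exponent of a ramified prime $p\ge5$ in the invariants of a quartic $S_4$ field $K$ with cubic resolvent $F$.
\begin{table}[!htbp]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
inertia & $\Disc(F)$ & $\Disc(K)$ & $\hgt(\tilde K)$\\ \hline
$(12)$ & 1 & 1 & 1\\ \hline
$(12)(34)$ & 0 & 2 & 1\\ \hline
$(123)$ & 2 & 2 & 4/3\\ \hline
$(1234)$ & 1 & 3 & 3/2\\ \hline
\end{tabular}
\caption{Tame exponents for $S_4$}
\end{table}

For $p\ge5$ and a conjugacy class $c$ of $S_4$, the algebras $K_p$ whose inertia group is generated by an element of $c$ have total mass
\begin{equation}\label{tamemass}
\sum\frac1{|\Aut K_p|}=\frac1{24}\,\sharp\{(\sigma,\tau)\in S_4\times c\mid\sigma\tau\sigma^{-1}=\tau^p\}=1.
\end{equation}

\subsection{Discriminant for $S_4\times H$}
In $S_4\times H$ the involutions generate the factor $S_4$, and $H$ is the centralizer of that factor. Also $S_4$ and $H$ have no common nontrivial quotient. Hence $(K,L)\mapsto\tilde KL$ is a bijection from the pairs of a quartic $S_4$ field $K$ and a Galois $H$ field $L$ to the Galois $S_4\times H$ fields.

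By a \emph{specification} $\Sigma$ we mean a square free modulus $q$ divisible by $6$, together with an algebra $K_p$ for each $p\mid q$. We write $K\in\Sigma$ if $K$ is a quartic $S_4$ field with $K\otimes\Q_p\simeq K_p$ for $p\mid q$, and with inertia of order at most $2$ at every other prime. For such $K$, let $u$ be the product of the primes $p\nmid q$ with inertia type $(12)$, and $w$ the product of those with inertia type $(12)(34)$. Define
$$n_\Sigma(u,w)=\sharp\{K\in\Sigma\text{ with parameters }u,w\},\qquad P_\Sigma(Z)=\sum_{uw\le Z}n_\Sigma(u,w).$$

Given $(K,L)$, let $q$ be the product of the primes which divide $6|H|\ram(L)$ or have inertia of order $3$ or $4$ in $\tilde K$. Let $\Sigma$ record the completions of $K$ at these primes. The pair $(L,\Sigma)$ is then \emph{admissible}, by which we mean that every prime dividing $6|H|\ram(L)$ divides $q$, and that $K_p$ has inertia of order $3$ or $4$ at the remaining $p\mid q$. Conversely, the pairs which give rise to an admissible $(L,\Sigma)$ are exactly the $(K,L)$ with $K\in\Sigma$.

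The factor $\hgt_p(\tilde KL)$ depends only on $K_p=K\otimes\Q_p$ and $L$, so we denote it by $\hgt_p(K_p,L)$. For admissible $(L,\Sigma)$ and $K\in\Sigma$, equation (\ref{tame}) gives
\begin{equation}\label{factor}
\hgt(\tilde KL)=h(L,\Sigma)\,uw,\qquad h(L,\Sigma)=\prod_{p\mid q}\hgt_p(K_p,L).
\end{equation}

\begin{lemma}\label{data}
The number of Galois $H$ fields unramified outside an integer $t$ is $O(t^\epsilon)$. The number of admissible pairs with modulus $q$ is $O(q^\epsilon)$, and each satisfies $q^{4/3}\ll h(L,\Sigma)\ll q^2$.
\end{lemma}
\begin{proof}
Take a central series of $H$ with factors of prime order. Two lifts of a homomorphism from $G_\Q$ through a factor of order $\ell$ differ by a character of order dividing $\ell$. Since $\ell$ is odd, at most $\ell^{\omega(t)}$ such characters are unramified outside $t$. So there are at most $|H|^{\omega(t)}$ fields. The second claim follows because the number of algebras $K_p$ is bounded independently of $p$. Finally, at each $p\mid q$ not dividing $6|H|$ the inertia group of the compositum has order at least $3$, and (\ref{tame}) applies.
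\end{proof}

\subsection{Malle's Prediction for $S_4\times H$}
The index of a permutation is the degree minus the number of its orbits. The number $a(G)$ is the least index of a nontrivial element, and $b(G)$ is the number of conjugacy classes of that index, up to invertible powers. In the regular representation an element of order $e$ has index $|G|(1-1/e)$. So for $G=S_4\times H$ the minimum is attained on the two classes of involutions, and $a(G)=12|H|$, $b(G)=2$. This agrees with Theorem \ref{main}.

\section{Product Lemma}
The product lemmas in \cite{Wang} count pairs taken from two independent sets. Our function $n_\Sigma(u,w)$ does not factor. Instead we will be able to sum over $u$ when $w$ is very small, and over $w$ when $w$ is not very small. These ranges overlap, and comparing them on the overlap identifies the main term. This comparison is the device used in \cite{Yuan}. We need a version that is uniform in a parameter $Q$.

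\begin{lemma}\label{product}
Put $\theta=\delta/(2\kappa+2)$ and $\nu=\theta\delta/2$. Let $Q\ge1$ and $0\le\alpha\le1$. Suppose that the real numbers $n(u,w)$, $\alpha(w)$, $\beta(u)$ and $E(u)\ge0$ satisfy the following for all positive integers $u,w$ and all $U,W\ge1$:
\begin{enumerate}
\item $\big|\sum_{u\le U}n(u,w)-\alpha(w)U\big|\le Qw^\kappa U^{1-\delta}$ and $\big|\sum_{w\le W}\alpha(w)-\alpha W\big|\le QW^{1-\delta}$;
\item $\big|\sum_{w\le W}n(u,w)-\beta(u)W\big|\le E(u)W^{1-\delta}$ and $\sum_{u\le U}E(u)\le QU^{1+\nu}$.
\end{enumerate}
Then there is a number $\gamma$ such that for all $Z\ge1$,
$$\sum_{uw\le Z}n(u,w)=\alpha Z\ln Z+\gamma Z+O_{\delta,\kappa}(QZ^{1-\nu/2}).$$
\end{lemma}
\begin{proof}
Let $W=U^\theta$, so that $W^{-\delta}=U^{-2\nu}$ and $W^\kappa U^{-\delta}\le U^{-\nu}$. The first hypothesis gives
\begin{equation}\label{rect}
\sum_{u\le U}\sum_{w\le W}n(u,w)=\alpha UW+O(QU^{1-\nu}W).
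\end{equation}
By the second, the same sum is $W\sum_{u\le U}\beta(u)+O(QU^{1-\nu}W)$. Therefore $\sum_{u\le U}\beta(u)=\alpha U+O(QU^{1-\nu})$ for every $U\ge1$. Partial summation now gives constants $\gamma_1,\gamma_2$ with
$$\sum_{u\le U}\frac{\beta(u)}u=\alpha\ln U+\gamma_1+O(QU^{-\nu}),\qquad\sum_{w\le W}\frac{\alpha(w)}w=\alpha\ln W+\gamma_2+O(QW^{-\delta}).$$

Choose $U$ with $UW=Z$, still with $W=U^\theta$. The pairs with $uw\le Z$ and $u\le U$ contribute
$$Z\sum_{u\le U}\frac{\beta(u)}u+O\Big(Z^{1-\delta}\sum_{u\le U}E(u)u^{\delta-1}\Big),$$
and this error is $O(QZ^{1-\delta}U^{\delta+\nu})=O(QZU^{-\nu})$. The pairs with $uw\le Z$ and $w\le W$ contribute
$$Z\sum_{w\le W}\frac{\alpha(w)}w+O(QZ^{1-\delta}W^{\kappa+\delta}),$$
and this error is again $O(QZU^{-\nu})$. Add the two contributions and subtract (\ref{rect}). Since $U\ge Z^{1/2}$, the lemma follows with $\gamma=\gamma_1+\gamma_2-\alpha$.
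\end{proof}

\section{Uniformity Estimates for $S_4$ Fields}
\subsection{Counting by the product of ramified primes}
In this section we prove Theorem \ref{rad}. We use the following consequence of the uniform Bombieri--Lang theorem \cite{Alp}. It is the case of one linear form in \cite[Proposition 3.6]{BP}, for a closed embedding whose first coordinate is $f$.

\begin{theorem}\label{UBL}
Let $\mathcal Y$ be a geometrically irreducible affine variety over $\Q$ of dimension at least $2$. Let $f:\mathcal Y\to\A^1$ be a dominant morphism whose geometric generic fibre is irreducible and of general type. Then there is a closed subset $\mathcal E\subsetneq\mathcal Y$, defined over $\Q$, such that the number of $y\in\mathcal Y(\Q)\setminus\mathcal E$ with $f(y)=b$ is bounded independently of $b\in\Z$.
\end{theorem}

Let $\mathsf O\subset\mathrm{SL}_3(\Z)$ be the group of signed permutation matrices of determinant $1$. It is the rotation group of the cube, and is isomorphic to $S_4$. Fix an even integer $r\ge2$ and put
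$$n=3r,\qquad d=n+8,\qquad\Gamma=\mathsf O^r\subset\mathrm{SL}_n(\Z),\qquad\mathcal Y=\A^n/\Gamma,\qquad f=x_1^d+\dots+x_n^d.$$
Since $d$ is even, $f$ is $\Gamma$-invariant and defines a function on $\mathcal Y$.

\begin{lemma}\label{gt}
The geometric generic fibre of $f:\mathcal Y\to\A^1$ is irreducible and of general type.
\end{lemma}
\begin{proof}
We work over an algebraically closed field of characteristic $0$ and take any $b\ne0$. The fibre over $b$ is the quotient by $\Gamma$ of $\{f=b\}\subset\A^n$. The latter is the affine part of a smooth Fermat hypersurface $\mathcal F\subset\mathbb P^n$, so the fibre is irreducible. By adjunction, the regular top forms on $\mathcal F$ are
$$g\cdot\mathrm{Res}\,\frac{dx_1\wedge\dots\wedge dx_n}{f-b},\qquad\deg g\le d-n-1=7.$$
Because $\Gamma\subset\mathrm{SL}_n$, such a form is $\Gamma$-invariant whenever the polynomial $g$ is.

An invariant regular top form descends to a rational form on a smooth projective model $\mathcal F'$ of $\mathcal F/\Gamma$, and the descended form is regular. Indeed, suppose it had order $m\le-1$ along a prime divisor. Along a divisorial valuation of the function field of $\mathcal F$ above it, with ramification index $e$, the original form would have order $em+e-1<0$. This is impossible for a regular top form on a smooth projective variety.

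Now let $g$ run through the constant $1$ and the power sums of degrees $2$, $4$, $6$ in each of the $r$ blocks of three variables. These $n$ power sums define a finite map $\A^n\to\A^n$. Hence the canonical map of $\mathcal F'$ is generically finite onto its image, and $\mathcal F'$ is of general type.
\end{proof}

For each quartic $S_4$ field $K$ choose a surjection $\phi_K:G_\Q\to\mathsf O$ that cuts out $\tilde K$, and put
$$\Lambda_K=\{x\in\bar\Z^3\mid\sigma(x)=\phi_K(\sigma)^{-1}x\text{ for all }\sigma\in G_\Q\}.$$
Here $\bar\Z$ is the ring of algebraic integers. We write $|x|$ for the Hermitian length on $\mathbb C^3$.

\begin{lemma}\label{lattice}
There are $v_1,v_2,v_3\in\Lambda_K$, linearly independent over $\mathbb C$, with $|v_i|\ge1$ and $|v_1||v_2||v_3|\le c_0\ram(K)$. The constant $c_0$ is absolute.
\end{lemma}
\begin{proof}
The group $\mathsf O$ permutes the six vectors $\pm e_i$ transitively. Let $T$ be the sextic field fixed by the stabilizer of $e_1$, and $F\subset T$ the cubic field fixed by the stabilizer of $\{\pm e_1\}$. The map $x\mapsto x_1$ identifies $\Lambda_K$ with the group $O_T^-$ of integers of $T$ with trace zero to $F$. The images of $x_1$ under the six embeddings of $T$ are $\pm x_1,\pm x_2,\pm x_3$. It follows that the length of $x_1$ in Minkowski space is $\sqrt2|x|$, and that $|x|\ge1$ for $x\ne0$. Since $T\otimes\mathbb C\simeq\mathbb C^6$, it also follows that $\Z$-independent vectors of $\Lambda_K$ are independent over $\mathbb C$.

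The sum $O_F\oplus O_T^-$ is orthogonal and lies between $2O_T$ and $O_T$. Therefore $\Lambda_K$ has covolume $O((\Disc(T)/\Disc(F))^{1/2})$. The permutation representation on the vectors $\pm e_i$ is the sum of the one on the three axes and of $\phi_K$. So $\Disc(T)/\Disc(F)$ is the Artin conductor of $\phi_K$. At a ramified prime $p\ge5$ the inertia group is generated by a nontrivial rotation, which fixes exactly a line, so the conductor exponent is $2$. The exponents at $2$ and $3$ are bounded. Thus the covolume is $O(\ram(K))$, and Minkowski's second theorem gives the $v_i$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{rad}}]
Let $N$ be the number of quartic $S_4$ fields with $\ram(K)\le Y$. Constants in this proof may depend on $r$. By Lemma \ref{gt} we can apply Theorem \ref{UBL} to $f$. Choose a nonzero polynomial $P$ on $\A^n$ which vanishes on the preimage of $\mathcal E$ and on the fixed space of every nontrivial element of $\Gamma$. Put $B=c_0Y\deg P$.

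Take any ordered tuple $(K_1,\dots,K_r)$ of these fields, and let $v_{j1},v_{j2},v_{j3}\in\Lambda_{K_j}$ be as in Lemma \ref{lattice}. Consider the points
$$x=\Big(\sum_{i=1}^3m_{ji}v_{ji}\Big)_{1\le j\le r}\in\mathbb C^n,\qquad m_{ji}\in\Z,\quad|m_{ji}|\le B/|v_{ji}|.$$
There are at least $(B^3/c_0Y)^r$ of them. Since $|v_{ji}|\le c_0Y$, each $m_{ji}$ takes more than $2\deg P$ values. Moreover $P(x)$ is a nonzero polynomial of degree $\deg P$ in the $m_{ji}$. By the Schwartz--Zippel lemma, $P(x)\ne0$ for at least half of the points.

Such a point has trivial stabilizer in $\Gamma$, so the Galois action on it determines every $\phi_{K_j}$. Different tuples therefore give different points, and altogether we obtain at least $\frac12N^r(B^3/c_0Y)^r$ points.

On the other hand, the $\Gamma$-orbit of each point $x$ is stable under $G_\Q$, so $x$ maps to $\mathcal Y(\Q)\setminus\mathcal E$. This map is at most $24^r$ to one. The value $f(x)$ is a rational algebraic integer of size $O(B^d)$. By Theorem \ref{UBL} the number of points is $O(B^d)$. Comparing the two counts,
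$$N^r\ll Y^rB^{d-3r}=Y^rB^8\ll Y^{r+8}.$$
So $N\ll_rY^{1+8/r}$ for every even $r$.
\end{proof}

\subsection{Local uniformity for the sum over $u$}
We first record Bhargava's count with an error that is polynomial in the local conditions.

\begin{lemma}\label{quartic}
Let $t$ be square free. For $p\mid t$ let $\mathcal S_p$ be any set of quartic \'etale $\Q_p$-algebras, and for $p\nmid t$ let $\mathcal S_p$ be the set of all of them. The number of quartic $S_4$ fields with $\Disc(K)\le X$ and $K\otimes\Q_p\in\mathcal S_p$ for all $p$ is
$$\frac5{24}\prod_p\Big(\Big(1-\frac1p\Big)\sum_{K_p\in\mathcal S_p}\frac1{|\Aut K_p|\Disc(K_p)}\Big)X+O(t^\kappa X^{1-\delta}).$$
\end{lemma}
\begin{proof}
Let $\mathcal V\simeq\Z^{12}$ be the lattice of pairs of integral ternary quadratic forms. We consider those orbits of $\mathrm{GL}_2(\Z)\times\mathrm{SL}_3(\Z)$ on $\mathcal V$ which give orders in quartic $S_4$ fields of absolute discriminant at most $X$. A maximal order corresponds to exactly one orbit, and maximality at $p$ is a condition modulo $p^2$ \cite{Bha04}. We use two estimates that come from \cite{BBP}, in the form given in \cite[Lemmas 4.1 and 4.2]{Yuan}.
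\begin{itemize}
\item The number of orbits that reduce into an invariant set $\Omega\subset\mathcal V/m\mathcal V$ is $\frac5{24}\zeta(2)^2\zeta(3)|\Omega|m^{-12}X+O(m^{12}X^{23/24+\epsilon})$.
\item For square free $l$, the number of orbits that are non-maximal at every $p\mid l$ is $O(6^{\omega(l)}X/l^2)$.
\end{itemize}
For $p\ge5$ a maximal quartic order over $\Z_p$ is tame, and so is determined by its reduction modulo $p^2$. For $p=2,3$ a fixed power of $p$ suffices. So maximality at $t$ together with the conditions $\mathcal S_p$ is a congruence condition to a modulus $O(t^2)$.

We impose maximality at the other primes by inclusion and exclusion over $l$ prime to $t$. Use the first estimate for $l\le X^{1/1000}$ and the second for larger $l$. The second estimate also bounds the tail of the series of densities. This gives a constant times $X$ with error $O(t^{24}X^{1-\delta})$. The constant is the stated product of masses by \cite[Theorem 2]{BSW15}.
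\end{proof}

For a specification $\Sigma$ with modulus $q$, define
\begin{equation}\label{alpha}
\alpha_\Sigma=\frac5{24}\prod_{p\mid q}\frac{(1-1/p)^2}{|\Aut K_p|}\prod_{p\nmid q}\Big(1-\frac1p\Big)^2\Big(1+\frac2p\Big).
\end{equation}
Note that $0<\alpha_\Sigma\le1$.

\begin{theorem}\label{usum}
There are numbers $\alpha_\Sigma(w)$ such that, uniformly in $\Sigma$, $w$ and $U,W\ge1$,
$$\sum_{u\le U}n_\Sigma(u,w)=\alpha_\Sigma(w)U+O((qw)^\kappa U^{1-\delta}),\qquad\sum_{w\le W}\alpha_\Sigma(w)=\alpha_\Sigma W+O(qW^{3/4}).$$
\end{theorem}
\begin{proof}
Put $\alpha_\Sigma(w)=0$ unless $w$ is square free and prime to $q$, as we now assume. Let $X=Uw^2\prod_{p\mid q}\Disc(K_p)$, so that $U\le X\ll q^3w^2U$. By Table 1, we must count the fields with $\Disc(K)\le X$ that have the given completions at $q$, inertia type $(12)(34)$ at $w$, and $p^2\nmid\Disc(K)$ for all $p\nmid qw$.

We detect the last condition by $\sum\mu(l)$ over $l$ prime to $qw$ with $l^2\mid\Disc(K)$. For $l\le R$ we apply Lemma \ref{quartic}, with total error $O((qw)^\kappa R^{\kappa+1}X^{1-\delta})$. The main term for $l$ is $O(Xl^{\epsilon-2})$. If $l>R$ and $l^2\mid\Disc(K)$, then $\ram(K)\le X/R$. By Theorem \ref{rad} and the divisor bound, these $l$ contribute $O(X^{1+\epsilon}/R)$. Taking $R$ to be a small power of $X$ proves the first formula. By (\ref{tamemass}) its constant is
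$$\alpha_\Sigma(w)=\frac5{24}\prod_{p\mid q}\frac{1-1/p}{|\Aut K_p|}\prod_{p\mid w}\Big(1-\frac1p\Big)\prod_{p\nmid qw}\Big(1-\frac1{p^2}\Big).$$

Write $\sum_w\alpha_\Sigma(w)w^{-s}=\zeta(s)\sum_mg(m)m^{-s}$. The Euler factor of the last series at $p\nmid q$ is
$$1-p^{-2}-(p^{-1}-p^{-2})p^{-s}-(1-p^{-1})p^{-2s}.$$
Hence $\sum|g(m)|m^{-3/4}\ll q$ and $\sum g(m)/m=\alpha_\Sigma$. This gives the second formula.
\end{proof}

\subsection{Local uniformity for the sum over $w$}
Here we need cancellation in short sums of coefficients of Artin $L$-functions, on average. Let $\mathcal A(Q)$ be the set of cubic $S_3$ fields and quartic $S_4$ fields $E$ with $\Disc(E)\le Q$. It has $O(Q)$ elements \cite{DH71,Bha05}. Define the representation $\rho_E$ by $\zeta_E(s)=\zeta(s)L(s,\rho_E)$. Let $\lambda_E$ be the completely multiplicative function with $\lambda_E(p)=\tr\rho_E(\Frob_p)$ for $p\nmid6\Disc(E)$, and $\lambda_E(p)=0$ for the other primes. Put $\delta_0=1/250$ and
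$$T_E(x)=\sum_{m\le x}\mu^2(m)\lambda_E(m),\qquad\mathcal M(E)=\sup_{x\ge1}\frac{|T_E(x)|}{x^{1-\delta_0}}\ge1.$$
The next lemma is a large sieve argument in the manner of Duke and Kowalski \cite{DK}.

\begin{lemma}\label{LS}
We have $\sum_{E\in\mathcal A(Q)}\mathcal M(E)\ll Q^{1+\epsilon}$.
\end{lemma}
\begin{proof}
The representation $\rho_E$ is irreducible, self-dual and monomial, and it determines $E$. For distinct $E,E'\in\mathcal A(Q)$, Mackey's formula therefore writes $L(s,\rho_E\otimes\rho_{E'})$ as a product of $L$-functions of nontrivial Hecke characters. So this function is entire, of degree at most $9$ and conductor at most $Q^6$. Likewise $L(s,\rho_E)$ is entire.

The series $\sum\mu^2(m)\lambda_E(m)m^{-s}$ is $L(s,\rho_E)$ times an Euler product which is $O(Q^\epsilon)$ for $\Re s\ge3/4$. Perron's formula truncated at height $x^{1/8}$ and the convexity bound give $T_E(x)\ll Qx^{9/10}$. So $T_E(x)\ll x^{1-\delta_0}$ for $x\ge Q^{20}$. Together with the trivial bound $T_E(x)\ll x^{1+\epsilon}$, this shows that $\mathcal M(E)\ll Q^{1/4}$ for every $E\in\mathcal A(Q)$.

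Now let $Q^\epsilon\le x\le Q^{20}$. Choose the least integer $j$ with $N=x^j\ge Q^{20}$. Then $j\ll1$ and $N\le Q^{40}$. We have $T_E(x)^j=\sum_{m\le N}c(m)\lambda_E(m)$, where $c(m)$ is independent of $E$, is bounded by the $j$-fold divisor function, and is supported on the set $\mathcal N$ of $(j+1)$-free integers.

For $E\ne E'$, the series $\sum_{m\in\mathcal N}\lambda_E(m)\lambda_{E'}(m)m^{-s}$ is $L(s,\rho_E\otimes\rho_{E'})$ times an Euler product which is $O(Q^{1/10})$ for $\Re s\ge3/4$. Moving the contour to $\Re s=3/4$ and using convexity, we get
$$\sum_{m\in\mathcal N}\lambda_E(m)\lambda_{E'}(m)e^{-m/N}\ll QN^{3/4}.$$
For $E=E'$ this sum is $O(Q^{1/20}N)$, since $\lambda_E(m)^2\le9^{j\omega(m)}$ on $\mathcal N$. As $Q^2N^{3/4}\le N$, each row of this Gram matrix has absolute sum $O(Q^{1/20}N)$. By duality,
$$\sum_{E\in\mathcal A(Q)}|T_E(x)|^{2j}\ll Q^{1/20}N\sum_{m\le N}c(m)^2\ll Q^{1/10}N^2.$$
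Hence $|T_E(x)|\le x^{1-\delta_0}$ for all but $O(Q^{1/10+80\delta_0})$ fields.

Apply this to every $x=i^{1/\delta_0}$ in $[Q^\epsilon,Q^{20}]$, with $i$ a positive integer. There are at most $Q^{20\delta_0}$ such points, so in total $O(Q^{1/2})$ fields are exceptional. The gap after the point $x$ has length $O(x^{1-\delta_0})$, and the terms of $T_E$ in this range are $O(Q^\epsilon)$. Below the first point we use the trivial bound. So $\mathcal M(E)\ll Q^\epsilon$ for every field that is not exceptional. The sum in the lemma is therefore $O(Q^{1+\epsilon}+Q^{3/4})$.
\end{proof}

\begin{theorem}\label{wsum}
There are numbers $\beta_\Sigma(u)$ and $E_\Sigma(u)\ge0$ such that, uniformly in $\Sigma$, $u$ and $U,W\ge1$,
$$\Big|\sum_{w\le W}n_\Sigma(u,w)-\beta_\Sigma(u)W\Big|\le E_\Sigma(u)W^{1-\delta_0/2},\qquad\sum_{u\le U}E_\Sigma(u)\ll q^5U^{1+\epsilon}.$$
\end{theorem}
\begin{proof}
We may assume that $u$ is square free and prime to $q$, and we only need square free $w$ prime to $uq$. The fields counted by $n_\Sigma(u,w)$ have a cubic resolvent $F$ whose discriminant has prime-to-$q$ part $u$. Fix such an $S_3$ field $F$, and a corresponding surjection $\bar\phi:G_\Q\to S_3$.

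Write $S_4=V\rtimes S_3$, with $V$ the Klein four group, and make $V$ a Galois module through $\bar\phi$. A class $x\in H^1(\Q,V)$ gives a lift $x\bar\phi:G_\Q\to S_4$ up to conjugation by $V$, and so a quartic algebra $K_x$. We have $K_0=F\times\Q$. The module $V$ is irreducible, its complements in $S_4$ are conjugate, and $S_3$ has trivial center. So $x\mapsto K_x$ is a bijection from the nonzero classes to the quartic $S_4$ fields with resolvent $F$.

Our conditions on $K_x$ are local. Let $f_v$ be the indicator function of the following subset of $H^1(\Q_v,V)$:
\begin{itemize}
\item for $v=\infty$, all classes;
\item for $p\mid q$, the classes that give the algebra $K_p$;
\item for $p\mid w$, the ramified classes;
\item for $p\nmid qw$, the unramified classes, meaning those that vanish on inertia.
\end{itemize}
The last condition is also the right one for $p\mid u$. Indeed, the coset of $V$ containing a transposition consists of two transpositions, which are conjugate under $V$, and two $4$-cycles.

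The alternating form on $V$ identifies $V$ with $\mathrm{Hom}(V,\mu_2)$. Poitou--Tate duality and the Greenberg--Wiles formula \cite{NSW} give the Poisson summation formula
\begin{equation}\label{poisson}
\sum_{x\in H^1(\Q,V)}\prod_vf_v(x)=\sum_{y\in H^1(\Q,V)}\prod_v\hat f_v(y),\qquad\hat f_v(y)=\frac1{|H^0(\Q_v,V)|}\sum_{z\in H^1(\Q_v,V)}f_v(z)\langle z,y\rangle_v,
\end{equation}
where $\langle\,,\rangle_v\in\{\pm1\}$ is the local Tate pairing. See \cite{AO} for this method. Without local conditions it gives the Dirichlet series of Cohen and Thorne \cite{CT}.

For odd $p$, the group $H^1(\Q_p,V)$ has order $|H^0(\Q_p,V)|^2$. The unramified classes form an isotropic subgroup of order $|H^0(\Q_p,V)|$, which is therefore its own annihilator. So $\hat f_p=f_p$ for $p\nmid qw$. For $p\mid w$, the transform vanishes on ramified classes, and on an unramified class $y$ it equals
$$\lambda_y(p)=|H^0(\Q_p,V)|\cdot\mathbf 1_{y_p=0}-1.$$
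This is the number of fixed points of Frobenius on the four letters under $y\bar\phi$, minus one. Hence $\lambda_y(p)=\lambda_{K_y}(p)$ for $y\ne0$, and $\lambda_0(p)=1+\lambda_F(p)$.

Let $\Sel(F)$ be the finite group of classes that are unramified at all $p\nmid q$. We have shown that (\ref{poisson}) equals
\begin{equation}\label{dual}
\sum_{y\in\Sel(F)}c_y\prod_{p\mid w}\lambda_y(p),\qquad c_y=\prod_{v\mid q\infty}\hat f_v(y)\ll4^{\omega(q)}.
\end{equation}
The numbers $c_y$ do not depend on $w$. The unwanted class $x=0$ contributes at most $1$, and only when $w=1$. It remains to sum each term of (\ref{dual}) over $w\le W$.

Put $E=K_y$ if $y\ne0$, and $E=F$ if $y=0$. Then $\Disc(E)$ has prime-to-$q$ part $u$, so $\Disc(E)\ll q^3u$. Define $g$ by
$$\prod_{p\nmid uq}(1+\lambda_y(p)p^{-s})=\zeta(s)^{e}\sum_m\frac{\mu^2(m)\lambda_E(m)}{m^s}\sum_m\frac{g(m)}{m^s},$$
where $e=1$ if $y=0$ and $e=0$ otherwise. We have $g(p)=0$ for $p\nmid uq$. Also $\lambda_E(2)=\lambda_E(3)=0$ and $|\lambda_E(p)|\le3<5^{3/4}$. So the Euler product for $g$ gives $\sum|g(m)|m^{-3/4}\ll(uq)^\epsilon$. The convolution $b=(\mu^2\lambda_E)*g$ therefore satisfies
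$$\sum_{m\le x}b(m)\ll(uq)^\epsilon\mathcal M(E)x^{1-\delta_0},\qquad\sum_{m\le x}|b(m)|\ll(uq)^\epsilon x^{1+\epsilon}.$$
For $y\ne0$ the first bound is already an estimate for the sum over $w$. For $y=0$ we must sum $1*b$, and the hyperbola method split at $\sqrt W$ gives
$$W\sum_m\frac{b(m)}m+O\big((uq)^\epsilon\mathcal M(F)W^{1-\delta_0/2}\big).$$

Summing over $F$ and $y$, we obtain the first claim with
$$E_\Sigma(u)\ll(uq)^\epsilon\sum_F\Big(\mathcal M(F)+\sum_{0\ne y\in\Sel(F)}\mathcal M(K_y)\Big).$$
As $u\le U$, $F$ and $y$ vary, the fields that occur here are distinct and have discriminant $O(q^3U)$. The second claim follows from Lemma \ref{LS}.
\end{proof}

\section{Proof of the Main Theorem}
We first restate Theorem \ref{rad} for composita. In this section all sums over $(L,\Sigma)$ run over admissible pairs, and $q$ is the modulus of $\Sigma$.

\begin{lemma}\label{tail}
For $R,Z\ge1$ we have $\sum_{(L,\Sigma),\,q\le R}P_\Sigma(Z)\ll(RZ)^{1+\epsilon}$.
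\end{lemma}
\begin{proof}
The sum counts pairs $(K,L)$ with $q\le R$ and $uw\le Z$, each once. The integer $t=quw\le RZ$ is a multiple of $\ram(K)$, and $L$ is unramified outside $t$. Given $K$, there are at most $RZ/\ram(K)$ choices of $t$. Given $t$, there are $O(t^\epsilon)$ choices of $L$ by Lemma \ref{data}. Finally $\sum_{\ram(K)\le RZ}1/\ram(K)\ll(RZ)^\epsilon$ by Theorem \ref{rad}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The condition $\Disc(\tilde KL)\le X$ is the same as $\hgt(\tilde KL)\le Y$. So by (\ref{factor}),
\begin{equation}\label{total}
N(S_4\times H,X)=\sum_{(L,\Sigma)}P_\Sigma\Big(\frac Y{h(L,\Sigma)}\Big).
\end{equation}

\textbf{1. Estimate each summand.}\\
By Theorems \ref{usum} and \ref{wsum}, the function $n_\Sigma$ satisfies the hypotheses of Lemma \ref{product} with $Q=O(q^\kappa)$, for suitable absolute $\delta$ and $\kappa$. After decreasing $\delta$, we get numbers $\gamma_\Sigma$ such that
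\begin{equation}\label{each}
P_\Sigma(Z)=\alpha_\Sigma Z\ln Z+\gamma_\Sigma Z+O(q^\kappa Z^{1-\delta})
\end{equation}
for all $\Sigma$ and all $Z\ge1$. We fix these values of $\delta$ and $\kappa$.\\

\textbf{2. Sum the constants.}\\
Let $R\ge2$ and apply (\ref{each}) with $Z=R^{\kappa/\delta}$. For $q\le R$ it gives $|\gamma_\Sigma|\le P_\Sigma(Z)/Z+O(\ln R)$. Lemmas \ref{tail} and \ref{data} then show that
$$\sum_{(L,\Sigma),\,q\le R}(\alpha_\Sigma+|\gamma_\Sigma|)\ll R^{1+\epsilon}.$$
Since $q^{4/3}\ll h(L,\Sigma)\ll q^2$, the two series
$$C=\sum_{(L,\Sigma)}\frac{\alpha_\Sigma}{h(L,\Sigma)},\qquad C'=\sum_{(L,\Sigma)}\frac{\gamma_\Sigma-\alpha_\Sigma\ln h(L,\Sigma)}{h(L,\Sigma)}$$
converge absolutely, and their terms with $q>R$ sum to $O(R^{-1/3+\epsilon})$. Every term of the first series is positive. There is at least one term, because $H$ is a Galois group over $\Q$ by the theorem of Scholz and Reichardt \cite[Chapter 2]{Ser}. So $C>0$.\\

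\textbf{3. Bound the terms with large modulus.}\\
Take $R=Y^{\delta/(2\kappa+4)}$. For large $Y$ we have $h(L,\Sigma)\le Y$ whenever $q\le R$. By (\ref{each}) and step 2, the terms of (\ref{total}) with $q\le R$ sum to
$$CY\ln Y+C'Y+O\big(R^{\kappa+2}Y^{1-\delta}+Y^{1+\epsilon}R^{-1/3}\big).$$
Next consider the terms with $T<q\le2T$, where $T\ge R$. For these, $Y/h(L,\Sigma)\le Z$ with $Z=O(YT^{-4/3})$. They vanish if $Z<1$. Otherwise Lemma \ref{tail} bounds their sum by $O((YT^{-1/3})^{1+\epsilon})$. Adding over $T=R,2R,4R,\dots$, the terms with $q>R$ contribute $O(Y^{1+\epsilon}R^{-1/3})$. This proves the theorem for any $\eta<\delta/(6\kappa+12)$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Put
\begin{equation}\label{mass}
m_p(L)=\sum_{K_p}\frac1{|\Aut K_p|\,\hgt_p(K_p,L)},
\end{equation}
where the sum is over all quartic \'etale $\Q_p$-algebras. For $p\nmid6|H|\ram(L)$, Table 1 and (\ref{tamemass}) give $m_p(L)=1+2p^{-1}+p^{-4/3}+p^{-3/2}$. Insert (\ref{alpha}) into the series for $C$, and sum over $\Sigma$ with $L$ fixed. A prime $p\nmid6|H|\ram(L)$ contributes $1+2p^{-1}$ when $p\nmid q$, and $p^{-4/3}+p^{-3/2}$ when $p\mid q$, in both cases multiplied by $(1-1/p)^2$. We obtain
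\begin{equation}\label{constant}
C=\frac5{24}\sum_L\prod_p\Big(1-\frac1p\Big)^2m_p(L).
\end{equation}
For trivial $H$ the only field is $L=\Q$, and $\ln Y=\frac1{12}\ln X$.
\end{proof}

\begin{remark}
The proof uses the exponents $4/3$ and $3/2$ in Table 1 only through the fact that they exceed $1$. If both are replaced by $2$, we get the ordering by the sextic action on pairs of letters. The Euler factor at $p\ge5$ then becomes $1-p^{-2}-2p^{-3}+2p^{-4}$, in agreement with \cite[Theorem 1.1]{Yuan}. If both are replaced by $1$, we get the ordering by $\ram(K)$. In that case step 2 fails, and we obtain only the upper bound of Theorem \ref{rad}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ALOWW} B. Alberts, R. J. Lemke Oliver, J. Wang and M. M. Wood, \emph{Inductive methods for counting number fields}, preprint, 2025.
\bibitem{AO} B. Alberts and E. O'Dorney, \emph{Harmonic analysis and statistics of the first Galois cohomology group}, Res. Math. Sci. 8 (2021).
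\bibitem{Alp} L. Alp\"oge et al., \emph{Uniform Bombieri--Lang}, proof in Lean, 2026; stated as Theorem 2.16 in \cite{BP}.
\bibitem{BBP} K. Belabas, M. Bhargava and C. Pomerance, \emph{Error estimates for the Davenport--Heilbronn theorems}, Duke Math. J. 153 (2010).
\bibitem{BF} K. Belabas and \'E. Fouvry, \emph{Discriminants cubiques et progressions arithm\'etiques}, Int. J. Number Theory 6 (2010).
\bibitem{BP} O. Ben-Porath, \emph{Enumerative Galois theory via uniform Bombieri--Lang}, arXiv:2612.46628.
\bibitem{Bha04} M. Bhargava, \emph{Higher composition laws III: the parametrization of quartic rings}, Ann. of Math. 159 (2004).
\bibitem{Bha05} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005).
\bibitem{BSTTTZ} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman and Y. Zhao, \emph{Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves}, J. Amer. Math. Soc. 33 (2020).
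\bibitem{BSW15} M. Bhargava, A. Shankar and X. Wang, \emph{Geometry-of-numbers methods over global fields I: prehomogeneous vector spaces}, arXiv:1512.03035.
\bibitem{BW08} M. Bhargava and M. M. Wood, \emph{The density of discriminants of $S_3$-sextic number fields}, Proc. Amer. Math. Soc. 136 (2008).
\bibitem{CT} H. Cohen and F. Thorne, \emph{Dirichlet series associated to quartic fields with given cubic resolvent}, Res. Number Theory 2 (2016).
\bibitem{DH71} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A 322 (1971).
\bibitem{DK} W. Duke and E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem{EV06} J. S. Ellenberg and A. Venkatesh, \emph{The number of extensions of a number field with fixed degree and bounded discriminant}, Ann. of Math. 163 (2006).
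\bibitem{KLST} P. Koymans, R. J. Lemke Oliver, E. Sofos and F. Thorne, \emph{Asymptotics for 6-torsion and $D_6$-extensions}, preprint, 2025.
\bibitem{KP} P. Koymans and C. Pagano, \emph{On Malle's conjecture for nilpotent groups}, Trans. Amer. Math. Soc. Ser. B 10 (2023).
\bibitem{M85} S. M\"aki, \emph{On the density of abelian number fields}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes 54 (1985).
\bibitem{Mal02} G. Malle, \emph{On the distribution of Galois groups}, J. Number Theory 92 (2002).
\bibitem{Mal04} G. Malle, \emph{On the distribution of Galois groups II}, Experiment. Math. 13 (2004).
\bibitem{MTTW} R. Masri, F. Thorne, W.-L. Tsai and J. Wang, \emph{Malle's conjecture for $G\times A$, with $G=S_3,S_4,S_5$}, preprint, 2020.
\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.
\bibitem{Ser} J.-P. Serre, \emph{Topics in Galois theory}, second edition, A K Peters, 2008.
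\bibitem{SV} A. Shankar and I. Varma, \emph{Malle's conjecture for Galois octic fields over $\Q$}, preprint, 2025.
\bibitem{Wang} J. Wang, \emph{Malle's conjecture for $S_n\times A$ for $n=3,4,5$}, Compos. Math. 157 (2021).
\bibitem{Wri89} D. J. Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. 58 (1989).
\bibitem{Yas} T. Yasuda, \emph{Manin's conjecture vs. Malle's conjecture}, preprint, 2015.
\bibitem{Yuan} H. Yuan, \emph{Counting sextic $S_4$-fields of type $6T7$}, arXiv:2612.14197.
\end{thebibliography}

\end{document}
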